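\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\def\Div{{\rm div}\,}
\def\Curl{{\rm curl}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bL}{\mathbf{L}}
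\newcommand{\bC}{\mathbf{C}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bXi}{\boldsymbol{\Xi}}
\newcommand{\btau}{\boldsymbol{\tau}}
\newcommand{\bzeta}{\boldsymbol{\zeta}}
\newcommand{\btheta}{\boldsymbol{\theta}}
\newcommand{\bgamma}{\boldsymbol{\gamma}}
\newcommand{\bsigma}{\boldsymbol{\sigma}}
\newcommand{\bdelta}{\boldsymbol{\delta}}
\newcommand{\bomega}{\boldsymbol{\omega}}

\begin{document}
\title{A derivation of Lighthill's large-amplitude elongated-body force law from the Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The paper derives the reactive force law of Lighthill's large-amplitude elongated-body theory from the three-dimensional incompressible Euler equations. The body has thickness $\eps$ and bends and twists with arbitrary amplitude. Its cross-sections need not be symmetric and may degenerate to slits, and its ends may be blunt, rounded or pointed. We prove that the law, extended to non-uniform streams, holds with relative error $O(\eps)$, and that this order is optimal. The result is local: the flow has to be potential and of bounded energy only near the part of the body under study, and any wake is allowed elsewhere. We also treat a body that swims freely in an Euler flow with vorticity. Its motion is $O(\eps)$-close to the one predicted by the elongated-body model as long as the ambient flow is smooth and the limit body stays away from the vorticity.
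\end{abstract}

\section{Introduction}\label{intro}

Slender bodies that bend in a fluid at high Reynolds number include eels and many other fish, narrow flags, towed cables and swimming robots. The standard model for the inertial load on such a body is the large-amplitude elongated-body theory of Lighthill~\cite{L71}. Consider a planar motion in still water. Let $s$ be the arclength of the centreline, $\btau$ and $\bn$ its tangent and normal, and $u\btau+w\bn$ its velocity. The model gives the force per unit length as
\begin{equation}\label{classic}
-\partial_t(mw\bn)+\partial_s\big(muw\bn-\tfrac12mw^2\btau\big),
\end{equation}
where $m(s)$ is the two-dimensional added mass of the cross-section. This replaces a nonlocal problem in a moving three-dimensional domain by a local formula. To the best of our knowledge, it has not been proved that \eqref{classic} is the limit of the load produced by the Euler equations. The present paper gives such a proof.

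The formula has a long history at the formal level. It extends the theory of airship hulls~\cite{Munk} and the small-amplitude theory of slender fish~\cite{L60}; see the review~\cite{Wu}. Three-dimensional motions were treated by asymptotic expansions in~\cite{CBL}, and non-uniform streams in~\cite{Rainey,CPB}. The associated flow field was studied recently in~\cite{EM}. Mathematical results concern neighbouring problems. Asymptotic expansions for elliptic equations outside a fixed thin body go back to~\cite{HK}; see also~\cite{MNP}. Slender-body theory for Stokes flow was justified in~\cite{MOS}. For perfect fluids, limits have been obtained for small rigid bodies in the plane~\cite{GLS} and for closed rigid filaments~\cite{GMS}. There the limit dynamics is driven by a circulation around the body. Swimmers of fixed thickness in potential flow were studied, for example, in~\cite{Saffman,Munnier}.

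The difficulty with \eqref{classic} is that the load is a small remainder. The pressure is of order one and acts on a surface of area $O(\eps)$, while the load is of order $\eps^2$. The pressure is also unbounded at the edges of fins, and a wake of energy $O(\eps^2)$ is as strong as the flow that produces the load. We therefore do not expand the pressure. We write the load in a weak form that contains only the velocity potential and its gradient, and estimate this form in reference coordinates, where the motion enters through the coefficients. A separate regularity argument shows that all distant parts of the flow act on the body through one harmonic function.

We obtain two results. Theorem~\ref{Th1} gives the load on any part of the body near which the flow is potential, with the optimal error $O(\eps)$. The limit law \eqref{law} is the one expected from \cite{L71,Rainey,CBL,CPB}; what is new is its proof, for general sections and ends and with no information about the distant flow. Theorem~\ref{Th2} concerns the coupled problem for a free swimmer in a rotational flow. It gives existence on a time interval independent of $\eps$ and convergence with rate $O(\eps)$. We do not construct a vortex sheet shed from the tail. If one is present, Theorem~\ref{Th1} applies at every station ahead of the tail, but it does not address the further assumption of~\cite{L71} that no load concentrates at the trailing edge.

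Section~\ref{s_model} describes the body, the flow and the load. Section~\ref{s_ebt} introduces the elongated-body model. Estimates for the cross-flow approximation are proved in section~\ref{s_est}, and the error bound for the load in section~\ref{s_conv}. Section~\ref{s_swim} treats free swimming, and section~\ref{s_concl} concludes.

\section{Mathematical model}\label{s_model}

The fluid has unit density. Throughout, $\eps>0$ is sufficiently small and constants $C$ do not depend on $\eps$.

\subsection{The body}\label{s_body}

We identify the plane of a cross-section with $\CC$. For $0<s<1$ let $K(s)$ be a compact subset of the closed unit disc. Its complement is the image of $\{|z|>1\}$ under a conformal map
\[
f(s,z)=c(s)z+c_0(s)+c_1(s)z^{-1}+\cdots,\qquad c(s)>0.
\]
Note that $c\le1$ and $|c_0|\le1$. We assume that $f$ is $C^1$ for $0<s<1$, $|z|>1$, and that
\begin{equation}\label{assumption}
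|\partial_zf|\le C_0\,c,\qquad |\partial_sf|\le C_0\,|z|/c,\qquad \int_0^1|\log c|\dd s\le C_0 .
\end{equation}

\begin{remark}\rm
For ellipses with semi-axes $a(s),b(s)\ge0$ one has $2f=(a+b)z+(a-b)/z$. Then \eqref{assumption} holds if $(a+b)(|a'|+|b'|)$ is bounded and $\log(a+b)$ is integrable. This covers spheroids, truncated cylinders, ribbons ($b=0$), and bodies that flatten into a fin. It also holds for $K(s)=a(s)K$, with $K$ convex or bounded by a smooth Jordan curve, if $aa'$ is bounded and $\log a$ is integrable.
\end{remark}

The motion is described by a centreline $\br(t,s)\in\RR^3$ and a frame $\bR(t,s)\in SO(3)$ with $\btau:=\partial_s\br=\bR\be_1$. They are defined for $0\le t\le T$, $-\ell\le s\le1+\ell$, and are $C^1$ in $t$ with values in smooth functions of $s$. We assume that for each $t$ the mapping
\[
\bxi(t,s,y)=\br(t,s)+\bR(t,s)(0,y)
\]
is an embedding of the closure of $D=(-\ell,1+\ell)\times\{|y|<\ell\}$. This holds for small $\ell$ if the centreline does not meet itself. No smallness of the deformation is required. With $\bF=\nabla_{s,y}\bxi$ and $J=\det\bF$ we have
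\begin{equation}\label{FJ}
\bF=\bR\big(\bI+O(|y|)\big),\qquad J=1+O(|y|).
\end{equation}
The body $B=B(t)$ is the closure of $\{\bxi(t,s,\eps\eta):0<s<1,\ \eta\in K(s)\}$. The fluid occupies the connected open set $\Omega=\Omega(t)=\RR^3\setminus B(t)$. By $\bV$ we denote a compactly supported field, smooth in $\bx$, which equals $\partial_t\bxi\circ\bxi^{-1}$ near $\br(t,[0,1])$. On this curve $\Div\bV=0$, since $J=1$ at $y=0$.

\subsection{The flow near the body}

Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the scalar product and the norm of $L^2(\Omega)$. Let $\XX$ be the space of all $\varphi\in H^1_{\rm loc}(\Omega)$ such that $\nabla\varphi\in L^2(\Omega)$ and $\varphi\in L^6$ near infinity. It is a Hilbert space with the norm $\|\nabla\varphi\|$. Its elements are square integrable near $B$ by Lemma~\ref{L_ineq} below. For a compactly supported $C^1$ field $\bG$ we set
\[
N(\varphi,\bG)=\int_\Omega\Div(\varphi\bG)\dd\bx .
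\]
This depends only on the values of $\bG$ near $B$. For a smooth body it equals $-\int_{\partial B}\varphi\,\bG\cdot\bn$, where $\bn$ points into the fluid. Define $\Psi[\bG]\in\XX$ by
\begin{equation}\label{Psi}
(\nabla\Psi[\bG],\nabla\varphi)=N(\varphi,\bG)\qquad\forall\,\varphi\in\XX .
\end{equation}
Thus $\Psi[\bG]$ is the decaying harmonic function with Neumann data $\bG\cdot\bn$.

Let $O\subset\RR^3$ be bounded and open. We call $\bu=\nabla\Phi$ a \emph{potential flow in $O$} if $\Phi\in H^1(O\setminus B)$ and
\begin{equation}\label{pot}
(\nabla\Phi,\nabla\varphi)=N(\varphi,\bV)\quad\text{for all $\varphi\in\XX$ with compact support in $O$}.
\end{equation}
This expresses incompressibility and impermeability. The Euler equations then hold in the fluid part of $O$ with the pressure $p=-\partial_t\Phi-\frac12|\nabla\Phi|^2$. The set $O$ need not contain the whole body.

\subsection{Weak formulation of the load}

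We measure the load by its work on virtual displacements. These are compactly supported fields $\bZ(t,\bx)$, $C^1$ in $t$ with values in smooth functions of $\bx$, which move each cross-section rigidly:
\begin{equation}\label{virt}
\bZ(t,\bxi(t,s,y))=\bzeta(t,s)+\btheta(t,s)\times\bR(t,s)(0,y)\quad\text{near }[0,1]\times\{0\}.
\end{equation}
The virtual stretch and the virtual shear are
\[
\lambda=\btau\cdot\partial_s\bzeta,\qquad\bgamma=(\partial_s\bzeta-\btheta\times\btau)_\perp ,
\]
where $\perp$ denotes the component normal to $\btau$. On the centreline $\Div\bZ=\lambda$. The condition $\bgamma=0$ says that the sections stay normal to the centreline, as they do in the actual motion. It can be met for every $\bzeta$ and every $\btheta\cdot\btau$.

For a smooth body and a smooth flow, the Euler equations give
\[
-\int_0^T\!\!\int_{\partial B}p\,\bZ\cdot\bn=\int_0^T\!\!\int_\Omega\big(\bu\cdot\partial_t\bZ+\bu\otimes\bu:\nabla\bZ+p\,\Div\bZ\big).
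\]
We insert the formula for $p$ and use the transport identity $\int_0^T\!\int_\Omega(\partial_t\phi+\Div(\phi\bV))=0$ with $\phi=\Phi\,\Div\bZ$. The right-hand side becomes
\begin{equation}\label{work}
W_\eps(\bZ)=\int_0^Tw_\eps\dd t,\qquad w_\eps=N(\Phi,\partial_t\bZ+\bV\Div\bZ)+S(\Phi,\bZ),
\end{equation}
where
\[
S(\varphi,\bZ)=\int_\Omega\big(\nabla\varphi\otimes\nabla\varphi-\tfrac12|\nabla\varphi|^2\bI\big):\nabla\bZ\dd\bx .
\]
In general we take the momentum balance \eqref{work} as the definition of the load. At sharp edges it accounts for suction forces as well as for the pressure.

\section{Elongated-body model}\label{s_ebt}

Put $k=f-cz-c_0$. Cauchy's estimates and the Schwarz lemma applied to \eqref{assumption} give
\[
|c'|+|c_0'|\le\frac Cc,\qquad|\partial_zk|\le\frac{Cc}{|z|^2},\qquad|k|\le\frac{Cc}{|z|},\qquad|\partial_sk|\le\frac{C}{c|z|}.
\]
In particular, $\big||f|-c|z|\big|\le C$. The plane flow caused by a translation of $K(s)$ with velocity $w\in\CC$ has the classical potential $\chi_w$, given by
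\[
\chi_w(s,f(s,z))={\rm Re}\,\big(\bar w\,k(s,z)-w\,c(s)/z\big).
\]
Up to a constant, $\chi_w-w\cdot\eta$ equals $-c\,{\rm Re}(\bar wz+w/z)$, which has zero normal derivative on $|z|=1$. By conformal invariance,
\begin{equation}\label{cell}
\int_{\CC\setminus K(s)}(\nabla\chi_w-w)\cdot\nabla\phi\dd\eta=0
\end{equation}
for every $\phi$ with bounded support and finite Dirichlet integral.

Let $|w|\le1$. The bounds for $k$ and interior estimates for harmonic functions yield
\begin{equation}\label{chi1}
|\chi_w|\le\frac{C}{1+|\eta|},\qquad\int_{\CC\setminus K(s)}|\nabla\chi_w|^2\le C,\qquad|\nabla\chi_w|\le\frac C{|\eta|^2}\quad\text{for }|\eta|\ge2 .
\end{equation}
At fixed $\eta$ we have $\partial_s\chi_w=\partial_s(\chi_w\circ f)-\nabla\chi_w\cdot\partial_sf$, and so $|\partial_s\chi_w||\partial_zf|\le C/|z|$. A change of variables gives
\begin{equation}\label{chi2}
\int_{\{|\eta|<\Lambda\}\setminus K(s)}|\partial_s\chi_w|^2\dd\eta\le C\log\frac{\Lambda}{c(s)}\qquad\text{for }\Lambda\ge2 .
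\end{equation}

Let $A(s)$ be the area of $K(s)$. The added mass is the symmetric matrix $M(s)$ with
\[
Mw\cdot w=\int_{\CC\setminus K(s)}|\nabla\chi_w|^2\dd\eta=(2\pi c^2-A)|w|^2-2\pi c\,{\rm Re}(c_1\bar w^2).
\]
Both $A$ and $M$ are Lipschitz on $(0,1)$ by \eqref{assumption}. We extend them by zero and set $\bM=\bR\,{\rm diag}(0,M)\,\bR^T$.

Let $H(t,\bx)$ be harmonic in $\bx$. It describes an ambient flow with velocity $\bU=\nabla H$ and pressure $P=-\partial_tH-\frac12|\bU|^2$. On the centreline put $\bv=\partial_t\br-\bU$ and $\bq=\bM\bv$. The elongated-body model gives the force $\eps^2\bL$ and the couple $\eps^2\bC$ per unit length, where
\begin{equation}\label{law}
\begin{aligned}
\bL&=-\partial_t\bq+\partial_s\big((\bv\cdot\btau)\bq-\tfrac12(\bq\cdot\bv)\btau\big)-(\bq\cdot\nabla)\bU-A\nabla P+\partial_s(AP\btau),\\
\bC&=\bq\times\bv_\perp .
\end{aligned}
\end{equation}
The corresponding work is
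\[
W_0(\bZ)=\langle\bL,\bzeta\rangle+\langle\bC,\btheta\rangle .
\]
Derivatives are taken in the sense of distributions in $(t,s)$, so a blunt end carries a point load. If $H$ is only bounded in time, then $\partial_tH$ on the centreline stands for $\partial_t(H\circ\br)-\partial_t\br\cdot\nabla H$, and likewise for $\partial_t\nabla H$. For planar motions with $H=0$, \eqref{law} reduces to \eqref{classic}.

\section{Estimates for the cross-flow approximation}\label{s_est}

In this section time is fixed, and all constants are uniform in $t$. We identify functions on $\bxi(D)$ with functions of $(s,y)$. Fix $\kappa_0\in C_c^\infty(D)$ equal to one on $[-\ell/2,1+\ell/2]\times\{|y|\le\ell/2\}$. Let $T_\rho=\bxi(D\cap\{|y|<\rho\})$. Let $\Omega_{\rm end}$ be the part of $T_{3\eps}\setminus B$ where ${\rm dist}(s,\{0,1\})<3\eps$.

For $2\eps\le\rho\le\ell/2$ let $\vartheta_\rho(y)$ be a cutoff that equals one for $|y|\le\rho$ and zero for $|y|\ge2\rho$, with $|\nabla\vartheta_\rho|\le C/\rho$. Denote by $\bar\varphi_\rho(s)$ the mean of $\varphi(s,\cdot)$ over $\rho<|y|<2\rho$. The Poincar\'e inequality on the annulus and Jensen's inequality give
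\begin{equation}\label{mean}
\begin{gathered}
\rho^{-2}\int_{T_{2\rho}\setminus T_\rho}|\varphi-\bar\varphi_\rho|^2+\int_{T_{2\rho}}|\nabla\bar\varphi_\rho|^2\le C\int_{T_{2\rho}\setminus T_\rho}|\nabla\varphi|^2,\\
\int_{T_{2\rho}}|\bar\varphi_\rho|^2\le C\int_{T_{2\rho}\setminus T_\rho}|\varphi|^2 .
\end{gathered}
\end{equation}
We measure traces on the lateral surface by
\[
\Gamma(\varphi)=\sup_{1<\varrho<2}\int_0^1\!\!\int_{|z|=\varrho}|\varphi(s,\eps f(s,z))|\,|\mathrm{d}z|\dd s .
\]

\begin{lemma}\label{L_ineq}
Let $O$ be a fixed bounded set. For all $\varphi\in\XX$,
\begin{equation}\label{ineq1}
\|\varphi\|_{L^2(O\setminus B)}+\eps^{-1}\|\varphi\|_{L^2(\Omega_{\rm end})}+|\log\eps|^{-\frac12}\,\Gamma(\varphi)\le C\|\nabla\varphi\| .
\end{equation}
If $\varphi$ has compact support in $\bxi(D)$, then also
\begin{equation}\label{ineq2}
\|\varphi\|_{L^2(T_\rho\setminus B)}\le C\rho^{\frac12}\|\nabla\varphi\|,\qquad\eps\le\rho\le\ell .
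\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ have finite Dirichlet integral on $\CC\setminus\eps K(s)$ and vanish for $|y|\ge\rho_1$, where $\rho_1\ge\eps$. Then $\phi(\eps f(s,z))=0$ for $|z|\ge\Lambda:=C\rho_1/(\eps c)$. We integrate along rays and use the Cauchy inequality and conformal invariance to get
\begin{equation}\label{circle}
\frac1\varrho\int_{|z|=\varrho}|\phi(\eps f)|^2|\mathrm{d}z|\le\log\frac\Lambda\varrho\int|\nabla\phi|^2\dd y,\qquad1<\varrho<\Lambda .
\end{equation}
The Jacobian of $z\mapsto\eps f$ is at most $C\eps^2c^2$. Integration over $\varrho<C\rho/(\eps c)$ therefore gives
\begin{equation}\label{slice}
\int_{\{|y|<\rho\}\setminus\eps K(s)}|\phi|^2\dd y\le C\rho^2\Big(1+\log\frac{\rho_1}\rho\Big)\int|\nabla\phi|^2\dd y,\qquad\eps\le\rho\le\rho_1 .
\end{equation}
The same argument in polar coordinates proves \eqref{slice} on slices that miss the body. Integrating in $s$ with $\rho_1=\ell$ we obtain \eqref{ineq2}.

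The Sobolev inequality outside the image of the cylinder $[-\ell/2,1+\ell/2]\times\{|y|\le\ell/2\}$ bounds $\varphi$ in $L^6$ there. Hence $\|\nabla(\kappa_0\varphi)\|\le C\|\nabla\varphi\|$. Now \eqref{ineq2} for $\kappa_0\varphi$ bounds the first term in \eqref{ineq1}. The third term is bounded by \eqref{circle} and the integrability of $\log c$.

For the second term, take $\rho=2\eps$ and $\varphi'=\kappa_0\varphi$. The function $\varphi-\vartheta_\rho(\varphi'-\bar\varphi'_\rho)$ equals $\bar\varphi'_\rho(s)$ near $B$, so it extends across $B$. By \eqref{mean}, its Dirichlet integral over $\RR^3$ is at most $C\|\nabla\varphi\|^2$. Hence $\|\varphi\|_{L^6(\RR^3\setminus T_{4\eps})}\le C\|\nabla\varphi\|$. By H\"older's inequality, the $L^2$ norm of $\varphi$ over the set $\{4\eps<|y|<5\eps,\ {\rm dist}(s,\{0,1\})<3\eps\}$ is at most $C\eps\|\nabla\varphi\|$. It remains to cut $\varphi$ off between $|y|=4\eps$ and $|y|=5\eps$ and to apply \eqref{slice} with $\rho=\rho_1=5\eps$.
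\end{proof}

We now construct an approximation to $\Psi[\bG]$. Let $w_G(s)\in\CC$ consist of the last two components of $\bR^T\bG(\br(s))$, and let $d(s)=\min\{s,1-s\}$. For $0<s<1$ set
\[
\bsigma_G=\kappa_0\,\bR\big(0,(\nabla\chi_{w_G})(s,y/\eps)\big),\qquad\psi_G=\eps\kappa\,\chi_{w_G}(s,y/\eps),\qquad\kappa=\kappa_0\min\Big\{1,\frac{d}{\eps+|y|}\Big\}.
\]
Elsewhere $\bsigma_G$ and $\psi_G$ are zero. We also set
\[
m(\bG,\bG')=\int_0^1\bM\,\bG(\br)\cdot\bG'(\br)\dd s .
\]
In the next two lemmas $\bG$ and $\bG'$ have $C^1$ norms at most one.

\begin{lemma}\label{L_cons}
We have $\psi_G\in\XX$ and
\begin{gather}
\|\bsigma_G\|\le C\eps,\qquad\int_\Omega|y||\bsigma_G|^2\le C\eps^3,\qquad\|\nabla\psi_G-\bsigma_G\|\le C\eps^{\frac32},\label{c1}\\
|N(\varphi,\bG)-(\bsigma_G,\nabla\varphi)|\le C\eps^{\frac32}\|\nabla\varphi\|\qquad\forall\,\varphi\in\XX.\label{c2}
\end{gather}
Moreover, each of the three numbers
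\begin{equation}\label{c3}
(\bsigma_G,\bsigma_{G'}),\qquad(\bsigma_G,\nabla\psi_{G'}),\qquad N(\psi_{G'},\bG)
\end{equation}
equals $\eps^2m(\bG,\bG')+O(\eps^3)$.
\end{lemma}

\begin{proof}
The first two bounds in \eqref{c1} follow from \eqref{chi1}. They imply $\||y|\bsigma_G\|\le C\eps^{3/2}$. For this reason the $O(|y|)$ terms in \eqref{FJ} fall within all the stated errors, and we may compute gradients and scalar products in the flat coordinates $(s,y)$.

Write $\chi=\chi_{w_G}$, evaluated at $(s,y/\eps)$. In flat coordinates,
\begin{equation}\label{diff}
\nabla\psi_G-\bsigma_G=(\kappa-\kappa_0)(0,\nabla\chi)+\eps\chi\nabla\kappa+\eps\kappa\,\partial_s\chi\,\be_1 .
\end{equation}
Let $\Sigma$ be the fluid part of $\{0<d<\eps+|y|\}$. We treat $d<3\eps$ and $d\ge3\eps$ separately in the first integral below. Then \eqref{chi1} gives
\begin{equation}\label{cone}
\int_\Sigma|\nabla\chi|^2\le C\eps^3+C\int_{3\eps}^1\frac{\eps^4}{s^2}\dd s\le C\eps^3,\qquad\int_\Sigma|\eps\chi\nabla\kappa|^2\le C\int_\CC\frac{\eps^4\dd y}{(\eps+|y|)^3}\le C\eps^3 .
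\end{equation}
Outside $\Sigma$ the first term in \eqref{diff} vanishes. The second is supported in $|y|\ge\ell/2$, where $\eps\chi$ and $\nabla\chi$ are $O(\eps^2)$. By \eqref{chi1}, \eqref{chi2} and \eqref{assumption}, the squared norm of the third term is at most $C\eps^4|\log\eps|$. This proves the last bound in \eqref{c1}. Since $\psi_G$ is continuous across the planes $s=0$ and $s=1$, we also get $\psi_G\in\XX$.

The value of $(\bsigma_G,\bsigma_{G'})$ follows from the definition of $M$. Next we multiply \eqref{diff}, written for $\bG'$, by $\bsigma_G$. The third term drops out, since $\bsigma_G$ has no axial component. The other two contribute $O(\eps^3)$ on $\Sigma$ by \eqref{cone}, and $O(\eps^4)$ outside $\Sigma$. This gives the value of $(\bsigma_G,\nabla\psi_{G'})$.

To treat $N$ we pass to the reference domain. The Piola identity, in the form used for flows in moving domains, e.g., in~\cite{LOV}, gives
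\[
N(\varphi,\bG)=\int\Div_{s,y}(\kappa_0\varphi\widehat\bG)\dd y\dd s,\qquad\widehat\bG=J\bF^{-1}\bG\circ\bxi ,
\]
where the integral is over the fluid part of $D$. Let $\beta(s)=\min\{1,(d/\eps-1)_+\}$ on $(0,1)$, and $\beta=0$ elsewhere. We split
\[
\widehat\bG=\beta\,(0,w_G)+\beta\big(\widehat\bG-(0,w_G)\big)+(1-\beta)\widehat\bG
\]
and denote the three contributions by $N_0$, $N_1$, $N_2$. By \eqref{cell},
\[
N_0=\int\beta\,\nabla\chi\cdot\nabla_y(\kappa_0\varphi)=\int\beta\kappa_0\nabla\chi\cdot\nabla_y\varphi+O(\eps^2)\|\nabla\varphi\| .
\]
For $N_1$ we apply the divergence theorem outside the surface $y=\eps f(s,z)$, $|z|=\varrho$, and let $\varrho\downarrow1$. The vector area element of this surface is
\[
\big(-\eps^2\,{\rm Re}(\overline{\partial_sf}\,z\,\partial_zf),\ \eps z\,\partial_zf\big)\,\varrho^{-1}|\mathrm{d}z|\dd s .
\]
By \eqref{assumption}, its axial component is $O(\eps^2)$ and its transverse component is $O(\eps)$. The transverse component of $\widehat\bG-(0,w_G)$ is $O(\eps)$ on the surface. In $N_2$ only the values of the field near $B$ matter, so we may cut it off on the scale $\eps$ around the two ends. Thus
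\begin{equation}\label{N12}
|N_1|\le C\eps^2\,\Gamma(\varphi),\qquad|N_2|\le C\int_{\Omega_{\rm end}}\big(|\nabla\varphi|+\eps^{-1}|\varphi|\big).
\end{equation}
We have $|\Omega_{\rm end}|\le C\eps^3$ and $\|(1-\beta)\bsigma_G\|\le C\eps^{3/2}$. Now \eqref{c2} follows from \eqref{ineq1}.

Finally, take $\varphi=\psi_{G'}$. Then $|\varphi|\le C\eps$ and $\|\nabla\varphi\|\le C\eps$, and the $L^2$ norm of $\nabla\varphi$ over $\{d<3\eps\}$ is $O(\eps^{3/2})$. So \eqref{N12} gives $N_1,N_2=O(\eps^3)$, while $N_0=(\bsigma_G,\nabla\psi_{G'})+O(\eps^3)$.
\end{proof}

In the energy norm, the cross-flow approximates the true flow with relative error $O(\eps^{1/2})$. The next lemma shows that the quantities which enter the load converge faster.

\begin{lemma}\label{L_main}
We have $\|\nabla\Psi[\bG]-\bsigma_G\|\le C\eps^{3/2}$, $\|\nabla\Psi[\bG]\|\le C\eps$ and
\begin{equation}\label{imp}
N(\Psi[\bG],\bG')=\eps^2m(\bG,\bG')+O(\eps^3).
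\end{equation}
If $\bZ$ satisfies \eqref{virt}, then
\begin{equation}\label{stress}
\Big|S(\Psi[\bG],\bZ)+\frac{\eps^2}2\int_0^1\lambda\,\bM\bG(\br)\cdot\bG(\br)\dd s\Big|\le C\big(\eps^3+\eps^{\frac52}\|\bgamma\|_{L^\infty}\big),
\end{equation}
with $C$ depending on $\|\bZ\|_{C^2}$.
\end{lemma}

\begin{proof}
Set $\bdelta_G=\nabla\Psi[\bG]-\bsigma_G$. By \eqref{Psi}, \eqref{c1} and \eqref{c2},
\[
|(\nabla(\Psi[\bG]-\psi_G),\nabla\varphi)|\le C\eps^{\frac32}\|\nabla\varphi\|\qquad\forall\,\varphi\in\XX.
\]
The choice $\varphi=\Psi[\bG]-\psi_G$ proves the first two bounds. Using them and \eqref{c3}, we find
\begin{equation}\label{orth}
(\bdelta_G,\bsigma_{G'})=(\bdelta_G,\nabla\psi_{G'})+O(\eps^3)=N(\psi_{G'},\bG)-(\bsigma_G,\nabla\psi_{G'})+O(\eps^3)=O(\eps^3).
\end{equation}
Since $N(\Psi[\bG],\bG')=(\bsigma_G+\bdelta_G,\bsigma_{G'}+\bdelta_{G'})$, this proves \eqref{imp}.

Next, $S(\varphi,\bZ)=(\bE\nabla\varphi,\nabla\varphi)$, where $2\bE=\nabla\bZ+\nabla\bZ^T-(\Div\bZ)\bI$. Let $\bE_0(s)$ be the value of $\bE$ on the centreline. As $\bE-\bE_0=O(|y|)$, the bounds \eqref{c1} give
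\[
S(\Psi[\bG],\bZ)=(\bE_0\bsigma_G,\bsigma_G)+2(\bE_0\bsigma_G,\bdelta_G)+O(\eps^3).
\]
By \eqref{virt}, on the centreline we have $(\btau\cdot\nabla)\bZ=\partial_s\bzeta$, and $(\ba\cdot\nabla)\bZ=\btheta\times\ba$ for $\ba\perp\btau$. Therefore
\[
2\bE_0\bsigma_G=-\lambda\bsigma_G+(\bgamma\cdot\bsigma_G)\btau .
\]
Here $\lambda\bsigma_G=\bsigma_{G'}$ with $\bG'=\lambda\kappa_0\bG$, so \eqref{c3} and \eqref{orth} apply to the first term. The second term is orthogonal to $\bsigma_G$, and its product with $\bdelta_G$ is at most $C\eps^{5/2}\|\bgamma\|_{L^\infty}$.
\end{proof}

\section{Convergence analysis}\label{s_conv}

\subsection{Preliminaries}

A solution of \eqref{pot} is influenced by the unknown flow outside $O$. We show that near the body this influence reduces to a harmonic function, up to an error much smaller than the load. The proof combines Widman's hole-filling argument~\cite{Widman} with finitely many steps of the method of reflections.

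\begin{lemma}\label{L_amb}
Let $\Phi$ satisfy \eqref{pot} with $\|\Phi\|_{H^1(O\setminus B)}\le C_1$, and let $O'\Subset O$. There are a function $h$, harmonic in $O'$, and a compactly supported field $\bG$, equal to $\bV-\nabla h$ in $O'$, such that
\[
\|h\|_{C^3(O')}+\|\bG\|_{C^1}\le C,\qquad\|\Phi-h-\Psi[\bG]\|_{H^1(O'\setminus B)}\le C\eps^3 .
\]
\end{lemma}

\begin{proof}
Call $e$ \emph{homogeneous} in an open set if it satisfies \eqref{pot} there with $\bV=0$. We first prove the following claim. There is $\alpha\in(0,\frac14]$ such that, if $e$ is homogeneous in $O_1$, $a=\|e\|_{H^1(O_1\setminus B)}$ and $O_2\Subset O_1$, then some $h$ harmonic in $O_2$ satisfies
\begin{equation}\label{step}
\|h\|_{H^1(O_2)}\le Ca,\qquad\|e-h\|_{H^1(O_2\setminus B)}\le C\eps^\alpha a .
\end{equation}

Let $\tilde\kappa$ be the product of $\kappa_0$ and a function in $C_c^\infty(O_1)$ that equals one on $O_2$. Then $e'=\tilde\kappa e$ satisfies
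\[
(\nabla e',\nabla\varphi)=(e\nabla\tilde\kappa,\nabla\varphi)-(\nabla\tilde\kappa\cdot\nabla e,\varphi)\qquad\forall\,\varphi\in\XX .
\]
We test with $\varphi=\vartheta_\rho^2(e'-\bar e'_\rho)$, where $2\eps\le\rho\le\ell/2$. By \eqref{mean} and \eqref{ineq2},
\[
\|\nabla\varphi\|\le Ca,\qquad\|\varphi\|+\|e\nabla\tilde\kappa\|_{L^2(T_{2\rho}\setminus B)}\le C\rho^{\frac12}a .
\]
So the right-hand side is at most $C\rho^{1/2}a^2$. On the left we apply Young's inequality and \eqref{mean} to the terms with $\nabla\vartheta_\rho$ and $\nabla\bar e'_\rho$. For $I(\rho)=\int_{T_\rho\setminus B}|\nabla e'|^2$ we obtain
\[
I(\rho)\le C\big(I(2\rho)-I(\rho)\big)+C\rho^{\frac12}a^2,\qquad\text{hence}\qquad I(\rho)\le\frac{C}{C+1}I(2\rho)+\rho^{\frac12}a^2 .
\]
The constant in front of $I(2\rho)-I(\rho)$ can be taken to depend only on $\bxi$, at the price of a constant in front of $\rho^{1/2}a^2$. Iteration gives $I(4\eps)\le C\eps^{2\alpha}a^2$, with $\alpha\in(0,\frac14]$ depending only on $\bxi$.

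Now let $\rho=2\eps$ and $\tilde e=e-\vartheta_\rho(e'-\bar e'_\rho)$. Near $B\cap O_2$ this function equals $\bar e'_\rho(s)$, and we extend it across $B$ by this formula. By \eqref{mean} and \eqref{ineq2},
\[
\|\tilde e-e\|_{H^1(O_2\setminus B)}+\|\tilde e\|_{L^2(O_2\cap B)}+\|\nabla\tilde e\|_{L^2(O_2\cap B)}\le C\eps^\alpha a .
\]
Since $e$ is homogeneous, it follows that
\[
\Big|\int_{O_2}\nabla\tilde e\cdot\nabla\varphi\Big|\le C\eps^\alpha a\|\nabla\varphi\|_{L^2(O_2)}\qquad\forall\,\varphi\in C_c^\infty(O_2).
\]
Thus the harmonic function $h$ with $h-\tilde e\in H^1_0(O_2)$ satisfies \eqref{step}.

To prove the lemma, fix an integer $n\ge3/\alpha$ and sets $O=O_0\Supset O_1\Supset\dots\Supset O_{2n}\Supset O'$. The function $e_0=\Phi-\Psi[\bV]$ is homogeneous in $O_0$ and has bounded norm. Suppose $e_j$ is homogeneous in $O_{2j}$, with norm $a_j$. Let $h_j$ be given by \eqref{step} on $O_{2j+1}$. Choose $\tilde\kappa_j\in C_c^\infty(O_{2j+1})$ equal to one on $O_{2j+2}$, and set
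\[
e_{j+1}=e_j-h_j+\Psi[\tilde\kappa_j\nabla h_j].
\]
For $\varphi$ supported in $O_{2j+2}$ we have $(\nabla h_j,\nabla\varphi)=N(\varphi,\tilde\kappa_j\nabla h_j)$. Hence $e_{j+1}$ is homogeneous in $O_{2j+2}$. Interior estimates give $\|\tilde\kappa_j\nabla h_j\|_{C^1}\le Ca_j$. By \eqref{step}, \eqref{ineq1} and Lemma~\ref{L_main}, $a_{j+1}\le C\eps^\alpha a_j$. We take $h=\sum_{j<n}h_j$ and $\bG=\bV-\sum_{j<n}\tilde\kappa_j\nabla h_j$. Then $\Phi-h-\Psi[\bG]=e_n$, and $a_n\le C\eps^3$.
\end{proof}

We also need an exact splitting of the load. For a harmonic function $h$ put
\[
\bQ_h=h\,\partial_t\bZ+\bV\Div(h\bZ)-\tfrac12|\nabla h|^2\bZ,\qquad\bG_h=\partial_t\bZ+\bV\Div\bZ+\Curl(\bZ\times\nabla h).
\]

\begin{lemma}\label{L_split}
At a fixed time, let $\bZ$ and $\partial_t\bZ$ have compact support in $O'$. Let $\Phi$ satisfy \eqref{pot} in $O'$, let $h$ be harmonic in $O'$, and put $\psi=\Phi-h$. Then
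\begin{equation}\label{split}
w_\eps=-\int_B\Div\bQ_h\dd\bx+N(\psi,\bG_h)+S(\psi,\bZ).
\end{equation}
\end{lemma}

\begin{proof}
Write $\bU=\nabla h$. This field is divergence-free and curl-free. Hence
\[
S(h,\bZ)=\int_\Omega\Div\big((\bU\cdot\bZ)\bU-\tfrac12|\bU|^2\bZ\big),
\]
and the mixed term in $S(h+\psi,\bZ)$ equals
\[
\big(\nabla\psi,\nabla(\bU\cdot\bZ)+\Curl(\bZ\times\bU)\big)=N(\bU\cdot\bZ,\bV-\bU)+N(\psi,\Curl(\bZ\times\bU)).
\]
In the last step we used \eqref{pot} with $\varphi=\bU\cdot\bZ$. We substitute these expressions in \eqref{work}. The terms without $\psi$ add up to $\int_\Omega\Div\bQ_h=-\int_B\Div\bQ_h$.
\end{proof}

\subsection{Error estimate}\label{s_err}

Let $\mathcal O\subset(0,T)\times\RR^3$ be a bounded open set with time slices $O(t)$, and let $\bZ$ be supported in $\mathcal O$. Suppose that the flow is potential in $O(t)$. Let $H$ be measurable on $\mathcal O$ and harmonic in $\bx$, and assume that for almost all $t$
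\begin{equation}\label{hyp}
\|\Phi\|_{H^1(O(t)\setminus B)}+\|H\|_{L^\infty(O(t))}\le C_1,\qquad\|\Phi-H\|_{L^2(O(t)\setminus B)}\le\mu .
\end{equation}
By compactness, for each $t$ we can choose sets $O'\Subset O\subset O(t)$ from a fixed finite family so that the supports of $\bZ(t)$ and $\partial_t\bZ(t)$ lie in $O'$, at a uniformly positive distance from $\partial O'$.

Fix $t$. We take $h$ and $\bG$ from Lemma~\ref{L_amb} and estimate the three terms of \eqref{split}. The function $\Div\bQ_h$ is Lipschitz, so \eqref{FJ} gives
\[
\int_B\Div\bQ_h\dd\bx=\eps^2\int_0^1A\,\Div\bQ_h(\br)\dd s+O(\eps^3).
\]
In the other two terms we may replace $\psi$ by $\Psi[\bG]$ at the cost $O(\eps^3)$. Then Lemma~\ref{L_main} applies, and $\bG=\bV-\nabla h$ on the support of $\bZ$. We arrive at
\begin{equation}\label{fixed}
|\eps^{-2}w_\eps-w_0(h)|\le C\big(\eps+\eps^{\frac12}\|\bgamma\|_{L^\infty}\big).
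\end{equation}
Here, with $\bv_h=\partial_t\br-\nabla h$ and all fields evaluated on the centreline,
\[
w_0(h)=\int_0^1\Big(-A\,\Div\bQ_h+\bM\bv_h\cdot\bG_h-\frac\lambda2\,\bM\bv_h\cdot\bv_h\Big)\dd s .
\]

Next we replace $h$ by $H$. By Lemma~\ref{L_amb}, Lemma~\ref{L_main} and \eqref{ineq1}, $\|h-H\|_{L^2(O'\setminus B)}\le\mu+C\eps$. Both functions are bounded and $|B|\le C\eps^2$, so a bound of the same form holds on all of $O'$. Interior estimates for the harmonic function $h-H$ now give
\begin{equation}\label{hH}
|w_0(h)-w_0(H)|\le C(\mu+\eps).
\end{equation}

It remains to check that
\begin{equation}\label{ident}
\int_0^Tw_0(H)\dd t=W_0(\bZ).
\end{equation}
By mollification in time we may assume that $H$ is smooth. Put $\phi=\Div(H\bZ)$. On the centreline $\Div\bV=0$, and therefore
\[
\Div\bQ_H=\partial_t(\phi\circ\br)+\Div(P\bZ)=\partial_t(\phi\circ\br)+\nabla P\cdot\bzeta+P\,\btau\cdot\partial_s\bzeta .
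\]
The first term vanishes after integration in time. The other two produce the last two terms of $\bL$. Further, $\partial_t\bZ=\partial_t\bzeta-(\bV\cdot\nabla)\bZ$ on the centreline, so
\[
\bG_H=\partial_t\bzeta-(\bv\cdot\btau)\partial_s\bzeta-\btheta\times\bv_\perp-(\bzeta\cdot\nabla)\bU+\lambda\bv .
\]
Since $\nabla\bU$ is symmetric, we get
\[
\bq\cdot\bG_H-\frac\lambda2\bq\cdot\bv=\bq\cdot\partial_t\bzeta-\big((\bv\cdot\btau)\bq-\tfrac12(\bq\cdot\bv)\btau\big)\cdot\partial_s\bzeta-\bzeta\cdot(\bq\cdot\nabla)\bU+\btheta\cdot(\bq\times\bv_\perp).
\]
This is the weak form of the remaining terms in \eqref{law}, which proves \eqref{ident}. Combining \eqref{fixed}--\eqref{ident} we obtain the first main result.

\begin{theorem}\label{Th1}
Assume the following:
\begin{enumerate}
\item the body is as in section~\ref{s_body}, with sections satisfying \eqref{assumption};
\item the flow is potential, in the sense of \eqref{pot}, on the time slices of a bounded open set $\mathcal O$;
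\item the potential $\Phi$ and the ambient potential $H$ satisfy \eqref{hyp};
\item the virtual displacement $\bZ$ is supported in $\mathcal O$ and satisfies \eqref{virt}.
\end{enumerate}
Then the load \eqref{work} and the elongated-body load \eqref{law} satisfy
\begin{equation}\label{err}
|\eps^{-2}W_\eps(\bZ)-W_0(\bZ)|\le C\big(\eps+\mu+\eps^{\frac12}\|\bgamma\|_{L^\infty}\big).
\end{equation}
The constant depends only on $C_0$, $C_1$, $\bxi$, $\mathcal O$ and $\bZ$.
\end{theorem}

Both $\Phi$ and $H$ may depend on $\eps$. The second condition in \eqref{hyp} only identifies the ambient flow: by Lemma~\ref{L_amb}, on a slightly smaller set every potential of bounded norm is $O(\eps)$-close to a harmonic function. Thus the error is $O(\eps)$ for displacements without shear. The case $\bgamma\ne0$ shows in addition that there is no distributed bending couple at order $\eps^2$.

\begin{remark}\rm
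The term $\eps$ in \eqref{err} cannot be improved. Let a straight circular cylinder with flat ends move along its axis $\be_1$ with a non-constant speed $a(t)$. Then $\Phi=a\Psi[\be_1]$, $H=0$ and $W_0=0$. Lemma~\ref{L_main} gives $\mu\le C\eps^{3/2}$. Take $\bZ=b(t)\be_1$ near the body. Then $S(\Phi,\bZ)=0$, see \eqref{Szero} below, and $W_\eps(\bZ)=\|\nabla\Psi[\be_1]\|^2\int ab'\dd t$. A bump function $\varphi$ of width $\eps$ at one end has $|N(\varphi,\be_1)|\ge\eps^2/C$ and $\|\nabla\varphi\|^2\le C\eps$. By \eqref{Psi}, $\|\nabla\Psi[\be_1]\|^2\ge\eps^3/C$.
\end{remark}

\begin{remark}\rm
Consider a swimmer in still water whose wake meets the body only at the tail $s=1$. Suppose that near each part $s\le s_0<1$ the flow is potential in a fixed neighbourhood, with $\|\Phi\|_{H^1}\to0$ uniformly in time. Let $\varpi(s)$ be a smooth weight that equals one near $s=0$ and vanishes near $s=1$. By Theorem~\ref{Th1}, the force on the body, weighted by $\varpi$ and divided by $\eps^2$, converges as a distribution in time to
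\[
-\frac{\mathrm d}{\mathrm dt}\int_0^1\varpi\,\bq\dd s-\int_0^1\varpi'\big((\bv\cdot\btau)\bq-\tfrac12(\bq\cdot\bv)\btau\big)\dd s .
\]
As $\varpi$ increases to one on $[0,1)$, this tends to
\[
-\frac{\mathrm d}{\mathrm dt}\int_0^1\bq\dd s+\big[(\bv\cdot\btau)\bq-\tfrac12(\bq\cdot\bv)\btau\big]_{s=1},
\]
which is the formula of~\cite{L71} for thrust and side force. Whatever the wake, it gives the force on the body ahead of the trailing edge.
\end{remark}

\section{Free swimming in a flow with vorticity}\label{s_swim}

\subsection{The coupled problem}

Now only the change of shape is prescribed. Let $\bxi^\flat$ be a motion as in section~\ref{s_body}, and let $\bxi=g(t)\circ\bxi^\flat$ with an unknown rigid motion $g(t)$. Denote by $\mathcal R$ the six-dimensional space of rigid velocity fields. Near the body, $\bV$ is the sum of $\bXi=\dot g\circ g^{-1}\in\mathcal R$ and a field determined by $t$ and $g$.

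The mass distribution $\nu_\eps$ of the body is $\eps^2$ times the image under $(s,\eta)\mapsto\bxi(t,s,\eps\eta)$ of a fixed finite measure on $\{\eta\in K(s)\}$. Let $\nu$ be the $s$-marginal of that measure. We assume that for every $t\in[0,T]$
\begin{equation}\label{inertia}
\int|\bZ(\br)|^2\dd\nu+m(\bZ,\bZ)>0\qquad\text{for all }\bZ\in\mathcal R\setminus\{0\}.
\end{equation}
This condition does not depend on $g$. It holds if $\nu$ has positive density and the centreline is never a straight segment.

The vorticity $\bomega(t)$ has compact support in $\Omega(t)$. Let $\bU$ be its Biot--Savart field in $\RR^3$. The fluid equations are
\begin{equation}\label{Euler}
\bu=\bU+\nabla\psi,\qquad\psi=\Psi[\bV-\bU],\qquad\partial_t\bomega=\Curl(\bu\times\bomega),
\end{equation}
where we omit cutoffs in the arguments of $\Psi$ and $N$. The field $\bu$ is divergence-free and satisfies the impermeability condition. Also $\partial_t\bU-\bu\times\bomega$ is curl-free in $\RR^3$, so $\partial_t\bu+(\bu\cdot\nabla)\bu$ is a gradient in $\Omega(t)$. Thus $\bu$ solves the Euler equations. Near the body $\bU=\nabla h$, and the flow is potential with $\Phi=h+\psi$. Newton's laws for the body read
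\begin{equation}\label{Newton}
-\int_0^Tb'\int\bV\cdot\bZ\dd\nu_\eps\dd t=W_\eps(b\kappa_B\bZ)\qquad\forall\,\bZ\in\mathcal R,\ b\in C_c^\infty(0,T).
\end{equation}
Here the cutoff $\kappa_B$ equals one near the body and is supported where the flow is potential.

The reduced problem has two parts. The field $\bU^0$ solves the Euler equations in $\RR^3$ with no body present. The motion $g^0$ solves Newton's laws with the load \eqref{law} in the ambient flow $\bU^0$:
\begin{equation}\label{Newton0}
-\int_0^Tb'\int\partial_t\br\cdot\bZ(\br)\dd\nu\dd t=W_0(b\kappa_B\bZ).
\end{equation}

\subsection{Error estimate}

We first write \eqref{Newton} as an equation for the impulse, in the spirit of Lagally's theorem~\cite{LM}. The tensor $\nabla\psi\otimes\nabla\psi-\frac12|\nabla\psi|^2\bI$ is symmetric, divergence-free in $\Omega$, and $O(|\bx|^{-4})$ at infinity. For $\bZ\in\mathcal R$ the matrix $\nabla\bZ$ is skew. Integration by parts therefore gives
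\begin{equation}\label{Szero}
S(\psi,\kappa_B\bZ)=-S(\psi,(1-\kappa_B)\bZ)=0 .
\end{equation}
By Lemma~\ref{L_split}, \eqref{Newton} is equivalent to $\frac{\mathrm d}{\mathrm dt}\mathcal I_\eps=\mathcal F_\eps$ in the dual of $\mathcal R$, where
\begin{align*}
\eps^2\mathcal I_\eps(\bZ)&=\int\bV\cdot\bZ\dd\nu_\eps+N(\psi,\bZ)-\int_B\bU\cdot\bZ\dd\bx,\\
\eps^2\mathcal F_\eps(\bZ)&=N(\psi,\Curl(\bZ\times\bU))-\int_B\Div\big((\bU\cdot\bZ)\bV-\tfrac12|\bU|^2\bZ\big)\dd\bx .
\end{align*}
Similarly, by \eqref{ident}, \eqref{Newton0} is equivalent to $\frac{\mathrm d}{\mathrm dt}\mathcal I_0=\mathcal F_0$, where
\begin{align*}
\mathcal I_0(\bZ)&=\int\bV\cdot\bZ\dd\nu+m(\bV-\bU,\bZ)-\int_0^1A\,\bU\cdot\bZ\dd s,\\
\mathcal F_0(\bZ)&=m(\bV-\bU,\Curl(\bZ\times\bU))-\int_0^1A\,\Div\big((\bU\cdot\bZ)\bV-\tfrac12|\bU|^2\bZ\big)\dd s .
\end{align*}
We regard these four expressions as functions of $(t,g,\bXi,\bU)$. Suppose that $g$ and $\bXi$ are bounded and that $\bU$ is bounded in $C^2$ near the centreline. Then \eqref{imp} and \eqref{FJ} give
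\begin{equation}\label{IF}
|\mathcal I_\eps-\mathcal I_0|+|\mathcal F_\eps-\mathcal F_0|\le C\eps .
\end{equation}
Both $\mathcal I_\eps$ and $\mathcal I_0$ are affine in $\bXi$, and the linear part of $\mathcal I_0$ is the form \eqref{inertia}. Hence the equations $\mathcal I_\eps=\iota$ and $\mathcal I_0=\iota$ have unique solutions $\bXi_\eps$ and $\bXi_0$. For bounded $\iota$ they satisfy $|\bXi_\eps-\bXi_0|\le C\eps$.

For the vorticity we use particle trajectories. Let $\bomega_0\in C_c^\infty(\RR^3)$ be the divergence-free initial vorticity. For a diffeomorphism $\bY$ of $\RR^3$ put
\[
\bU[\bY](\bx)=\frac1{4\pi}\int\frac{\big(\nabla\bY(\ba)\,\bomega_0(\ba)\big)\times(\bx-\bY(\ba))}{|\bx-\bY(\ba)|^3}\dd\ba .
\]
This is the Biot--Savart field of $\bomega=(\nabla\bY\bomega_0/\det\nabla\bY)\circ\bY^{-1}$. If $\bY(t)$ is the flow of a field $\tilde\bu$, then $\partial_t\bomega=\Curl(\tilde\bu\times\bomega)$. We use the following result from \cite[Section~4.1]{MB}. With respect to the norm $|\bY|_*=|\bY(0)|+\|\nabla\bY\|_{C^{0,1/2}}$, the map $\bY\mapsto\bU[\bY]\circ\bY$ is locally Lipschitz on the set $\{\inf\det\nabla\bY>\frac12\}$.

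Suppose that the reduced problem has a solution on $[0,T]$, with $\bU^0$ smooth, and that its centreline does not meet the support of $\bomega^0(t)=\Curl\bU^0(t)$. Let $\bY^0$ be the flow of $\bU^0$, and let $\iota^0(t)$ be the value of $\mathcal I_0$ along the solution. Choose a smooth compactly supported cutoff $\kappa_\omega(t,\bx)$ that equals one near the support of $\bomega^0(t)$ and vanishes near the centreline. Consider the ordinary differential equation
\begin{equation}\label{ODE}
\dot\bY=\bU[\bY]\circ\bY+(\kappa_\omega\nabla\psi)\circ\bY,\qquad\dot g=\bXi_\eps\circ g,\qquad\dot\iota=\mathcal F_\eps ,
\end{equation}
in which $\psi$ and $\mathcal F_\eps$ are evaluated with $\bU=\bU[\bY]$ and $\bXi=\bXi_\eps$. We restrict $(\bY,g,\iota)$ to the ball of radius $\delta$ around $(\bY^0,g^0,\iota^0)(t)$. We fix $\delta$, independently of $\eps$, so small that three properties hold on these balls:
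\begin{itemize}
\item $\kappa_\omega=1$ near $\bY({\rm supp}\,\bomega_0)$;
\item the body stays at a fixed positive distance from the support of $\kappa_\omega$;
\item $\bY\mapsto\bU[\bY]\circ\bY$ is Lipschitz, uniformly in $t$.
\end{itemize}
By the first property, every solution of \eqref{ODE} in these balls yields a solution of \eqref{Euler}--\eqref{Newton}.

For fixed $\eps$, the right-hand side of \eqref{ODE} is bounded and Lipschitz in $(\bY,g,\iota)$. To see this, note that the kernel of $\bU[\bY]$ is smooth near the body, so $\bU[\bY]$ is Lipschitz in $\bY$ there in every $C^k$ norm. In the frame moving with $g$, the operator $\Psi$ is linear, bounded and independent of the unknowns. Finally, $\psi$ is harmonic near the support of $\kappa_\omega$, so $\|\kappa_\omega\nabla\psi\|_{C^k}\le C_k\|\nabla\psi\|$.

The right-hand side is also continuous in $t$. For $t$ near $t_0$, extend $\bxi^\flat(t)\circ\bxi^\flat(t_0)^{-1}$ from a neighbourhood of the body to a diffeomorphism $\tilde\bxi$ of $\RR^3$. We choose it equal to the identity outside a compact set and tending to the identity in $C^2$ as $t\to t_0$. Pulled back by $\tilde\bxi$, problem \eqref{Psi} is posed on a fixed space. It has the coefficient matrix $\tilde J\tilde\bF^{-1}\tilde\bF^{-T}$ and the data $\tilde J\tilde\bF^{-1}\bG\circ\tilde\bxi$, where $\tilde\bF=\nabla\tilde\bxi$ and $\tilde J=\det\tilde\bF$. Both are continuous in $t$, and hence so is the solution. By Picard's theorem, \eqref{ODE} has a solution until it leaves the balls.

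The reduced solution satisfies \eqref{ODE} with $\psi$ omitted and with $\bXi_0$, $\mathcal F_0$ in place of $\bXi_\eps$, $\mathcal F_\eps$. This reduced right-hand side is Lipschitz and does not depend on $\eps$. By \eqref{IF} and the bound $\|\nabla\psi\|\le C\eps$ of Lemma~\ref{L_main}, the two right-hand sides differ by at most $C\eps$ on the balls. If $g(0)$ and $\dot g(0)$ are the same for both problems, then $|\iota(0)-\iota^0(0)|\le C\eps$. Gronwall's inequality gives
\[
|\bY-\bY^0|_*+|g-g^0|+|\iota-\iota^0|\le C\eps
\]
as long as the solution stays in the balls. For small $\eps$ it therefore stays there up to time $T$. The equation for $g$ then bounds $\dot g-\dot g^0$. We have proved the second main result.

\begin{theorem}\label{Th2}
Assume the following:
\begin{enumerate}
\item the change of shape $\bxi^\flat$ is as in section~\ref{s_body}, and \eqref{assumption} and \eqref{inertia} hold;
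\item $\bU^0$ is a smooth solution of the Euler equations on $[0,T]\times\RR^3$, equal to the Biot--Savart field of its compactly supported vorticity $\bomega^0$;
\item $g^0\in C^1[0,T]$ solves the elongated-body equations \eqref{Newton0}, and for each $t$ its centreline does not meet the support of $\bomega^0(t)$.
\end{enumerate}
Then for all small $\eps$ the coupled problem \eqref{Euler}--\eqref{Newton}, with the initial data $\bomega^0(0)$, $g^0(0)$, $\dot g^0(0)$, has a solution on $[0,T]$ such that
\[
\max_{0\le t\le T}\big(|g-g^0|+|\dot g-\dot g^0|\big)\le C\eps .
\]
The trajectories of the fluid particles that carry vorticity differ from those of $\bU^0$ by at most $C\eps$.
\end{theorem}

\section{Conclusions}\label{s_concl}

The reactive force law of large-amplitude elongated-body theory is the thin-body limit of the Euler load wherever the flow next to the body is potential. The proof needs no smallness of the motion, no smoothness of the pressure and no description of the distant flow, and it gives the optimal order $O(\eps)$. For a swimmer that sheds no vorticity, the model also predicts the trajectory through a rotational flow with error $O(\eps)$. The nonlinear flow within distance $O(\eps)$ of a shedding trailing edge is not covered. Whether it contributes a concentrated load at finite incidence is left open.

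\begin{thebibliography}{99}
\bibitem{CBL} F.~Candelier, F.~Boyer, A.~Leroyer, Three-dimensional extension of Lighthill's large-amplitude elongated-body theory of fish locomotion, J. Fluid Mech. 674 (2011).
\bibitem{CPB} F.~Candelier, M.~Porez, F.~Boyer, Note on the swimming of an elongated body in a non-uniform flow, J. Fluid Mech. 716 (2013).
\bibitem{EM} C.~Eloy, S.~Michelin, Flow associated with Lighthill's elongated-body theory, arXiv:2409.20162.
\bibitem{GLS} O.~Glass, C.~Lacave, F.~Sueur, On the motion of a small body immersed in a two-dimensional incompressible perfect fluid, Bull. Soc. Math. France 142 (2014).
\bibitem{GMS} O.~Glass, D.~Meyer, F.~Sueur, preprint on the zero-radius limit of a closed rigid filament in a three-dimensional perfect fluid.
\bibitem{HK} R.~A.~Handelsman, J.~B.~Keller, Axially symmetric potential flow around a slender body, J. Fluid Mech. 28 (1967).
\bibitem{LM} L.~Landweber, T.~Miloh, Unsteady Lagally theorem for multipoles and deformable bodies, J. Fluid Mech. 96 (1980).
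\bibitem{L60} M.~J.~Lighthill, Note on the swimming of slender fish, J. Fluid Mech. 9 (1960).
\bibitem{L71} M.~J.~Lighthill, Large-amplitude elongated-body theory of fish locomotion, Proc. R. Soc. Lond. B 179 (1971).
\bibitem{LOV} A.~Lozovskiy, M.~A.~Olshanskii, Yu.~V.~Vassilevski, A quasi-Lagrangian finite element method for the Navier--Stokes equations in a time-dependent domain, arXiv:1707.06401.
\bibitem{MB} A.~J.~Majda, A.~L.~Bertozzi, Vorticity and Incompressible Flow, Cambridge University Press, 2002.
\bibitem{MNP} V.~Maz'ya, S.~Nazarov, B.~Plamenevskij, Asymptotic Theory of Elliptic Boundary Value Problems in Singularly Perturbed Domains, Birkh\"auser, 2000.
\bibitem{MOS} Y.~Mori, L.~Ohm, D.~Spirn, Theoretical justification and error analysis for slender body theory, Comm. Pure Appl. Math. 73 (2020).
\bibitem{Munk} M.~M.~Munk, The aerodynamic forces on airship hulls, NACA Report 184 (1924).
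\bibitem{Munnier} A.~Munnier, Locomotion of deformable bodies in an ideal fluid: Newtonian versus Lagrangian formalisms, J. Nonlinear Sci. 19 (2009).
\bibitem{Rainey} R.~C.~T.~Rainey, Slender-body expressions for the wave load on offshore structures, Proc. R. Soc. Lond. A 450 (1995).
\bibitem{Saffman} P.~G.~Saffman, The self-propulsion of a deformable body in a perfect fluid, J. Fluid Mech. 28 (1967).
\bibitem{Widman} K.-O.~Widman, H\"older continuity of solutions of elliptic systems, Manuscripta Math. 5 (1971).
\bibitem{Wu} T.~Y.~Wu, A review on fish swimming and bird/insect flight, arXiv:1006.1927.
\end{thebibliography}

\end{document}
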